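\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\Nb}{\mathcal N}
\newcommand{\Fl}{\mathcal F}
\newcommand{\A}{\mathsf A}
\newcommand{\dd}{\,\mathrm d}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Semi-geostrophic equations with variable Coriolis parameter]{Failure of global existence for the semi-geostrophic equations with variable Coriolis parameter}
\author{Claude}
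\date{Autonomous unpublished manuscript}

\begin{abstract}
When the Coriolis parameter $f$ is constant, the 3D incompressible semi-geostrophic (SG) equations have global-in-time weak solutions obeying Cullen's stability principle. We prove that this theory does not extend to a Coriolis parameter that depends on latitude. In a periodic channel, for every smooth non-constant profile $\varphi$ and every sufficiently small $\e\ne0$, the SG equations with $f=1+\e\varphi$ have smooth, strictly stable initial data that generate no global stable weak solution. This includes the $\beta$-plane. Weak solutions are only required to conserve energy and to transport zonal momentum and potential temperature in an integrated sense, so Lagrangian solutions are excluded in particular. The proof uses semi-discrete optimal transport to construct a seven-particle state that locally maximises the energy. Near it we find states at which the conservation laws push the solution out of the stable class.
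\end{abstract}

\maketitle

\section{Introduction}

The semi-geostrophic (SG) equations describe stratified flow on scales large enough for rotation to dominate. We consider them in the periodic channel
\[
\Omega=\TT\times D,\qquad \TT=\R/\Z,\qquad D=(-a,a)\times(-1,1),
\]
where $x_1$, $x_2$, $x_3$ represent longitude, latitude and height. The velocity $u$, which is tangent to $\partial\Omega$, and the geopotential $p$ satisfy
\begin{equation}\label{eq:SG}
\begin{gathered}
(\partial_t+u\cdot\nabla)m=f\,(Jm-u_h),\qquad (\partial_t+u\cdot\nabla)\theta=0,\qquad \nabla\cdot u=0,\\
m=f^{-1}\nabla_hp,\qquad\theta=\partial_3p .
\end{gathered}
\end{equation}
The subscript $h$ selects the two horizontal components, and $J(m_1,m_2)=(-m_2,m_1)$. Thus $Jm$ is the \emph{geostrophic wind} and $\theta$ is the \emph{potential temperature}. The \emph{Coriolis parameter} $f=f(x_2)>0$ is given. Solutions must obey \emph{Cullen's stability principle}
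\begin{equation}\label{eq:stab}
D^2p+f^2(e_1\otimes e_1+e_2\otimes e_2)-\frac{f'}{f}\,(\nabla_hp,0)\odot e_2\ \ge\ 0,
\end{equation}
where $\xi\odot\eta=\frac12(\xi\otimes\eta+\eta\otimes\xi)$. The horizontal block of this matrix is the symmetric part of $f^2I+fD_hm$; see \cite{SC,CCF,Cbook}. For $f=1$, condition \eqref{eq:stab} says that $p+\frac12|x_h|^2$ is convex.

Global weak solutions have been available for constant $f$ since the work of Benamou and Brenier \cite{BB}. Whether they exist for variable $f$, which is the physically relevant case at large scales, has remained open. The purpose of this paper is to show that in general they do not.

\subsection{Summary of results}
Let $F(x_2)=-a+\int_{-a}^{x_2}f$ and $M=m_2+F$. Up to sign, $M$ is the absolute zonal momentum. The \emph{geostrophic energy} is
\[
E(p)=\int_\Omega\big(\tfrac12|m|^2-\theta x_3\big)\dd x .
\]
By \eqref{eq:SG}, the material derivative of $M$ is $\partial_1p$, and that of $\frac12|m|^2-\theta x_3$ is $-u\cdot\nabla p$. Writing $p_t=p(t,\cdot)$, we obtain two laws in which $u$ does not appear:
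\begin{gather}
E(p_t)=E(p_0),\label{eq:energy}\\
\int_\Omega\zeta(M_t,\theta_t)\dd x=\int_\Omega\zeta(M_0,\theta_0)\dd x+\int_0^t\!\!\int_\Omega\partial_M\zeta(M,\theta)\,\partial_1p\dd x\dd t'\qquad\forall\,\zeta\in C^1_c(\R^2).\label{eq:law}
\end{gather}
By a \emph{weak solution} we mean any continuous curve of stable states satisfying \eqref{eq:energy} and \eqref{eq:law}; see Definition~\ref{def:weak}. The class is deliberately large, since we are going to prove that it can be empty. It contains all stable classical and Lagrangian solutions (Lemma~\ref{lem:lag}). For constant $f$ it contains the particle solutions and their limits (Remark~\ref{rmk:const}).

\begin{thm}[Non-existence of weak solutions]\label{thm:main}
Let $a>0$, and let $\varphi\in C^\infty([-a,a])$ be non-constant with mean zero. There exists $\e_0>0$ such that the following holds for $f=1+\e\varphi$ whenever $0<|\e|\le\e_0$. For every $\tau>0$ there is a strictly stable $p_0\in C^\infty(\overline\Omega)$ that is not the initial value of any weak solution on $[0,\tau]$.
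\end{thm}

The choice $\varphi(x_2)=x_2$ is the $\beta$-plane. The mean-zero condition only normalises the average of $f$. Theorem~\ref{thm:main} follows from a stronger statement: on an open set of data, stability can be maintained only by losing a definite amount of energy.

\begin{thm}[Stability forces a loss of energy]\label{thm:loss}
For $f$ as in Theorem~\ref{thm:main} there is a stable state $\overline p$ with the following property. For every $\tau>0$ there exists $\delta>0$ such that, if $p\in C([0,\tau];H^1(\Omega))$ is a curve of stable states satisfying \eqref{eq:law} and $\|\nabla p_0-\nabla\overline p\|_{L^2}\le\delta$, then $E(p_t)<E(p_0)-\delta$ for some $t\in[0,\tau]$.
\end{thm}

The proof builds on the approach of Bourne, Egan, Lavier and Pelloni \cite{BELP} and its incompressible precursor \cite{BEPW}. In that approach a finite set of particles with distinct potential temperatures is an exact state of the fluid. Each particle occupies a Laguerre cell, and the energy is computed from a finite-dimensional concave dual functional of class $C^2$. Those papers use particle states to approximate solutions. We use one as an extremiser.

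If $f'\ne0$, then a cell on which $M$ and $\theta$ are constant violates \eqref{eq:stab}, unless $\partial_1p=0$ there. Restoring stability lowers the energy by an amount of order $\e$, and the less $M$ is allowed to vary in the cell, the larger this amount is. We therefore maximise a functional
\[
\Phi=E-\int_\Omega\zeta(M,\theta)\dd x+\text{constant}
\]
over stable states near a particle state, where $\zeta$ penalises the variation of $M$ in each cell. By \eqref{eq:energy} and \eqref{eq:law}, the rate of change of $\Phi$ along a weak solution is a function of the state alone. We show that this rate is \emph{positive} at every maximiser, so no solution can start there. The rate is odd under $x_1\mapsto-x_1$, so the particle state has to break this symmetry of the channel. We achieve this with a ring of cells whose longitudes wind once around $\TT$.

Our data are far from rest. The theorems do not address the sphere, large variations of $f$, or two-dimensional models. Nor do they rule out a theory in which energy is dissipated or \eqref{eq:law} fails. They show that any global theory of stable solutions in the channel must allow one of these two things.

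\subsection{Background}
In the SG approximation the momentum of a fluid parcel is replaced by its geostrophic value, while the parcel still moves with the full velocity \cite{Hoskins,Cbook}. There is no evolution equation for $u$. Instead $u$ is determined by an equation that is elliptic when the matrix in \eqref{eq:stab} is positive definite. Physically, \eqref{eq:stab} excludes fast inertial and convective instabilities, which would invalidate the approximation \cite{SC}. For constant $f$, the coordinates $x_h+m/f$ remove $u$ from the equations. For variable $f$ the form $\mathrm dm_1+f(x_2)\dd x_1$ is not closed, and only the coordinate $M$ survives. Salmon \cite{Salmon} recovers a Hamiltonian structure by modifying the equations; our results do not concern such modified models.

\subsection{Previous results}
For constant $f$, global weak solutions in geostrophic coordinates were constructed in \cite{BB} and, for measure-valued data, in \cite{Loeper}. Lagrangian solutions in physical space are due to Cullen and Feldman \cite{CF}. Eulerian solutions, for suitable data, are due to Ambrosio, Colombo, De Philippis and Figalli \cite{ACDF1,ACDF2}. Particle states were introduced by Cullen and Purser \cite{CP}, and they are the basis of the existence proofs in \cite{BEPW,BELP}.

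For variable $f$, Cullen, Douglas, Roulstone and Sewell \cite{CDRS} identified stable states with energy minimisers and gave a formal solution procedure for shallow water on the sphere. The rigorous results closest to ours are local in time. Cheng, Cullen and Feldman \cite{CCF} proved short-time existence and uniqueness for smooth, strictly stable data in the periodic 2D and shallow water models. Silini \cite{Silini} proved short-time existence on bounded 2D domains with a conformally flat metric. We know of no earlier theorem that proves or disproves global existence for variable $f$.

Three further ideas are borrowed. Extremising the SG energy under rearrangement constraints is a tool of nonlinear stability theory; see Cullen and Douglas \cite{CD}. Our particle state is modelled on the twisted states of a ring of coupled oscillators \cite{WSG}. The final step is an instance of Nagumo's tangency condition for the invariance of a closed set \cite{Nagumo}.

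\subsection{Outline of the paper}
Section~\ref{sec:prelim} defines stable states and weak solutions, and recalls what we need about Laguerre cells. The particle state is constructed in Section~\ref{sec:discrete}. In Section~\ref{sec:cell} we study a convex problem that measures the cost of stabilising one cell. Section~\ref{sec:max} shows that this problem governs the maximisers of $\Phi$ as $\e\to0$. Theorems~\ref{thm:main} and~\ref{thm:loss} are proved in Section~\ref{sec:nonex}. Two routine arguments are deferred to Appendices~\ref{app:lag} and~\ref{app:dense}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Assumptions and notation}
The following conventions are in force throughout.
\begin{itemize}
\item $\varphi$ is as in Theorem~\ref{thm:main}, $f=1+\e\varphi$, and $B$ is a primitive of $(\varphi')^2$.
\item $\e>0$ is small. Negative $\e$ is covered by replacing $\varphi$ with $-\varphi$.
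\item Points of $\Omega$ are written $x=(x_1,w)$ with $w=(x_2,x_3)\in D$. A \emph{translation} is always a translation in $x_1$.
\item Functions in $H^1(\Omega)$ are taken modulo constants, with norm $\|\nabla\cdot\|_{L^2}$.
\item $q(s)=\frac12\operatorname{dist}(s,\Z)^2$.
\item Densities are identified with measures, and $\#$ denotes the pushforward.
\item $C$ and $c_0$ denote positive constants that are independent of $\e$ and may change from line to line.
\end{itemize}

\subsection{The SG equations with variable Coriolis parameter}

\begin{defn}[Stable state]
A function $p\in H^1(\Omega)$ is \emph{stable} if \eqref{eq:stab} holds in the sense of distributions. A function $p\in C^\infty(\overline\Omega)$ is \emph{strictly stable} if the matrix in \eqref{eq:stab} is positive definite on $\overline\Omega$.
\end{defn}

\begin{defn}[Weak solution]\label{def:weak}
A curve $p\in C([0,\tau];H^1(\Omega))$ of stable states is a \emph{weak solution} if \eqref{eq:energy} and \eqref{eq:law} hold for all $t\in[0,\tau]$.
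\end{defn}

\begin{defn}[Lagrangian solution]
A curve $p\in C([0,\tau];H^1(\Omega))$ of stable states with $\nabla p$ bounded is a \emph{Lagrangian solution} if there are measure-preserving maps $X_t:\Omega\to\overline\Omega$ with the following properties. Almost every trajectory is absolutely continuous, $\dot X\in L^1((0,\tau)\times\Omega)$, and for each $t$, almost everywhere in $\Omega$,
\begin{equation}\label{eq:lag}
\theta_t(X_t)=\theta_0(X_0),\qquad m_t(X_t)=m_0(X_0)+\int_0^tf(X_r)\big(Jm_r(X_r)-(\dot X_r)_h\big)\dd r .
\end{equation}
\end{defn}

A stable classical solution is Lagrangian, with $X$ the flow of $u$.

\begin{lemma}\label{lem:lag}
Every Lagrangian solution is a weak solution.
\end{lemma}

This is proved in Appendix~\ref{app:lag}.

It is convenient to use $F(x_2)$ as the second coordinate. Since $f$ has mean one, $F$ maps $[-a,a]$ onto itself. Define $P$ by
\[
p(x)=P(x_1,F(x_2),x_3)-\tfrac12F(x_2)^2 .
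\]
For $\eta=(\xi_1,f\xi_2,\xi_3)$, the quadratic form \eqref{eq:stab} evaluated at $\xi$ equals
\[
D^2P(\eta,\eta)+f^2\eta_1^2-f'f^{-2}\,\partial_1P\,\eta_1\eta_2 .
\]
\emph{From now on, except in Appendix~\ref{app:lag}, $x$ denotes the new coordinates and states are represented by $P$.} We regard $f$, $b=f'/f^2$ and the volume density $\sigma=1/f$ as functions of the new $x_2$. Then $\sigma(\Omega)=|\Omega|$ and, uniformly,
\begin{equation}\label{eq:coeff}
f^2=1+2\e\varphi+O(\e^2),\qquad b=\e\varphi'+O(\e^2),\qquad\sigma=1+O(\e).
\end{equation}
We have $(M,\theta)=\nabla_wP$, and $\mathrm dx$ is replaced by $\mathrm d\sigma$ in \eqref{eq:law}. Stability and the energy become
\begin{gather}
\Qc[P]:=D^2P+f^2\,e_1\otimes e_1-b\,\partial_1P\;e_1\odot e_2\ \ge\ 0,\label{eq:Q}\\
E=H(P)+\frac12\int_\Omega(M^2+x_2^2)\dd\sigma,\qquad H(P):=\int_\Omega\Big(\frac{(\partial_1P)^2}{2f^2}-w\cdot\nabla_wP\Big)\dd\sigma .\label{eq:H}
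\end{gather}

\begin{lemma}[Properties of stable states]\label{lem:stable}
There is $C_0>0$ such that the following hold for small $\e$.
\begin{enumerate}
\item[(a)] If $P$ is stable, then $|\partial_1P|\le2$, and $\widetilde P+\frac12x_1^2$ is convex on $\R\times D$, where
\[
\widetilde P=\frac{P+\frac12C_0\e x_2^2}{1+C_0\e}.
\]
\item[(b)] For fixed $\e$, a bounded sequence of stable states has a subsequence that converges weakly in $H^1$ to a stable state, with gradients converging almost everywhere.
\item[(c)] Every stable state is an $H^1$-limit of smooth, strictly stable states.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:Q}, $\partial_{11}P\ge-2$. Since $\partial_1P$ is periodic with mean zero in $x_1$, it follows that $|\partial_1P|\le2$. Then \eqref{eq:coeff} and \eqref{eq:Q} give $D^2P\ge-(1+C_0\e)e_1\otimes e_1-C_0\e\,e_2\otimes e_2$, which is (a). Part (b) follows from (a), the compactness of convex functions, and the fact that $\Qc$ is affine. Part (c) is proved in Appendix~\ref{app:dense}.
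\end{proof}

\subsection{Semi-discrete optimal transport}
Let $X$ be $\overline\Omega$ or $\overline D$, with a positive continuous density $\sigma$. Take finitely many $c_i\in C(X)$ such that all level sets of $c_i-c_j$, $i\neq j$, are negligible. Take masses $\mu_i>0$ with sum $\sigma(X)$. The \emph{Laguerre cells} and the \emph{dual functional} are
\[
L_i(\psi)=\{x\in X:c_i+\psi_i\le c_j+\psi_j\ \forall\,j\},\qquad\mathcal D(\psi)=\int_X\min_i(c_i+\psi_i)\dd\sigma-\sum_i\mu_i\psi_i .
\]

\begin{thm}[{\cite{AHA}, \cite[Theorems 1.3 and 2.1]{KMT}}]\label{thm:sdot}\leavevmode
\begin{enumerate}
\item[(a)] $\mathcal D$ is concave and $C^1$, with $\partial_i\mathcal D=\sigma(L_i(\psi))-\mu_i$. Its maximum is attained. It equals the minimum of $\sum_i\int_{X_i}c_i\dd\sigma$ over partitions of $X$ with $\sigma(X_i)=\mu_i$, and the cells of a maximiser form a minimising partition.
\item[(b)] Let $X=\overline D$, let the $c_i$ be affine with distinct gradients, and let $\chi$ be smooth. Then $\int_{L_i(\psi)}\chi\dd w$ is a $C^1$ function of $\psi$ wherever all cells have positive area. For $j\ne i$, its derivative in $\psi_j$ is $|\nabla c_i-\nabla c_j|^{-1}\int_{L_i\cap L_j}\chi\dd\mathcal H^1$.
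\end{enumerate}
\end{thm}

In \cite{KMT}, part (b) is stated for probability densities $\chi$; the general case follows by linearity. By concavity, if the maximiser of $\mathcal D$ is unique up to a constant, then maximisers for nearby $(c_i,\sigma)$, in the uniform norm, are close to it up to a constant.

For $y\in\TT$ and $z\in\R^2$ define the cost
\[
c(x;y,z)=q(x_1-y)-w\cdot z .
\]
Fix masses $\mu_i$ and vectors $z_i=(M_i,\theta_i)$ with distinct $\theta_i$; this is the well-preparedness condition of \cite{BEPW,BELP}. Given longitudes $y=(y_i)$, let $\T_\e(y)$ be the maximum of $\mathcal D$ for $X=\overline\Omega$, $c_i=c(\cdot\,;y_i,z_i)$ and $\sigma=1/f$. The function $\T_\e$ is continuous and invariant under common translations of the $y_i$, and $\T_\e\to\T_0$ uniformly. For $\e=0$ and optimal weights $\psi$, the \emph{particle state} $P=-\min_i(c_i+\psi_i)$ is stable and $H(P)=\T_0(y)$.

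\begin{rmk}[Constant Coriolis parameter]\label{rmk:const}
For $\e=0$, the particle dynamics of \cite{BEPW} is the Hamiltonian system $\mu_i\dot M_i=\partial_{y_i}E$, $\mu_i\dot y_i=-\partial_{M_i}E$, $\dot\theta_i=0$. Here $\partial_{y_i}E=\int_{L_i}\partial_1P\dd x$, so particle solutions satisfy \eqref{eq:energy} and \eqref{eq:law}. Both laws pass to the limit of many particles, by the stability of optimal transport maps. Thus the method of \cite{BEPW} produces global weak solutions, in the sense of Definition~\ref{def:weak}, from all Lipschitz stable data. This remark is not used below.
\end{rmk}

\section{A discrete local maximiser of the energy}\label{sec:discrete}

This section concerns $\e=0$. We construct a particle state that locally maximises $\T_0$ and has one cell with a prescribed asymmetry.

For $S\subset D$ of positive area, let $\chi_S$ be the mean of $\chi$ over $S$, and set
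\[
\langle\chi,\tilde\chi\rangle_S=\int_S(\chi-\chi_S)(\tilde\chi-\tilde\chi_S)\dd w,\qquad\J(S)=\frac{\langle B,\varphi\rangle_S}{\langle B,B\rangle_S^{2/3}} .
\]
On the cell of a particle with longitude $y_i$ we use the coordinates $(s,w)$, where $s=x_1-y_i\in[-\frac12,\frac12]$.

\begin{prop}[A twisted particle state]\label{prop:twist}
There exist masses $\mu_i$, vectors $z_i$ with distinct $\theta_i$, and longitudes $y_i^*$, for $0\le i\le6$, with the following properties.
\begin{enumerate}
\item[(i)] Modulo translations, $y^*$ is a strict local maximiser of $\T_0$. The optimal weights $\psi^*$ for $y^*$ are unique up to a constant.
\item[(ii)] Each cell $L_i=L_i(\psi^*)$ is a convex polytope in the coordinates $(s,w)$. The areas of its sections at fixed $s\in[-\frac12,\frac12]$ are bounded below by a positive constant, and $\int_{L_i}s\dd x=0$.
\item[(iii)] $\varphi'\ne0$ on $L_2$. If $S_s\subset D$ is the section of $L_2$ at $s$, and $W(s)=\int_s^{1/2}r|S_r|\dd r$, then
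\[
\kappa:=\int_{-1/2}^{1/2}\operatorname{sgn}(s)\,|s|^{1/3}\,W(s)^{2/3}\J(S_s)\dd s<0 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a tessellation of the cross-section.}
Choose $x_0\in(-a,a)$ with $\varphi'(x_0)\ne0$. Choose $\delta>0$ such that $[x_0-6\delta,x_0+6\delta]$ lies in $(-a,a)$ and contains no zero of $\varphi'$. Put $v=(x_2-x_0)/\delta$ and define
\begin{gather*}
\ell_1=0,\qquad\ell_2=v+2x_3,\qquad\ell_3=5x_3,\qquad\ell_4=-v+6x_3,\\
\ell_5=-2v+4x_3,\qquad\ell_6=-v+x_3,\qquad\ell_0=2v+\tfrac52x_3-5 .
\end{gather*}
The seven coefficients of $x_3$ are distinct. For $h\in\R^7$, let $D_i(h)\subset\overline D$ be the set where $\ell_i-h_i$ is maximal, and let $\mu_i=|D_i(0)|$.

Read the indices $1,\dots,6$ cyclically. In the coordinates $(v,x_3)$ we have $\ell_{j+1}-\ell_j=\det(b_j,(v,x_3))$, where
\[
b_1=(2,-1),\qquad b_2=(3,1),\qquad b_3=(1,1),\qquad b_{j+3}=-b_j .
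\]
These points are ordered anticlockwise and lie on $\partial D$. Hence $D_j(0)$ is the sector between $b_{j-1}$ and $b_j$, except that $D_0(0)=\{v+\frac12x_3\ge5\}$ is removed from the second sector. In particular,
\[
D_2(0)=\{|x_3|\le1,\ \max(-2x_3,3x_3)\le v\le5-\tfrac12x_3\}.
\]
Let $G(h)=\int_D\max_i(\ell_i-h_i)\dd w$. This function is convex. By Theorem~\ref{thm:sdot}, applied in the coordinates $(v,x_3)$, it is $C^2$ near $0$, with $\nabla G(0)=-\mu$ and
\begin{equation}\label{eq:hess}
D^2G(0)(k,k)=\delta\sum_{j=1}^6(k_{j+1}-k_j)^2+2\delta(k_0-k_2)^2 .
\end{equation}
The same theorem gives, for smooth $\chi=\chi(v)$ and at $h=0$,
\begin{equation}\label{eq:rays}
\frac{\partial}{\partial h_1}\int_{D_2(h)}\chi\dd w=\delta\int_0^1\chi(2r)\dd r,\qquad\frac{\partial}{\partial h_3}\int_{D_2(h)}\chi\dd w=\delta\int_0^1\chi(3r)\dd r .
\end{equation}

Let $\alpha_j$ be the derivative of $\J(D_2(h))$ in $h_j$ at $h=0$. We claim that $\alpha_1\ne\alpha_3$ if $\delta$ is small. The functional $\J$ changes only by a non-zero constant factor if we replace $\mathrm dw$ by $\mathrm dv\dd x_3$, and $B$ and $\varphi$ by
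\[
\frac{B-B(x_0)}{\delta\varphi'(x_0)^2}\qquad\text{and}\qquad\frac{\varphi-\varphi(x_0)}{\delta\varphi'(x_0)} .
\]
As $\delta\to0$, both functions converge to $v$ uniformly on $D_2(0)$, which is a fixed polygon in the coordinates $(v,x_3)$. By \eqref{eq:rays} and the chain rule, it therefore suffices to prove the claim with $\J(S)$ replaced by $\langle v,v\rangle_S^{1/3}$. In that case $\alpha_3-\alpha_1$ is a positive multiple of
\[
\int_0^1\big((3r-\bar v)^2-(2r-\bar v)^2\big)\dd r=\tfrac53-\bar v,
\]
where $\bar v$ is the mean of $v$ over $D_2(0)$. Every horizontal slice of $D_2(0)$ has its midpoint in $\{v>2\}$, so $\bar v>2$. The claim follows, and we fix $\delta$ accordingly.

\emph{Step 2: the dual functional for widely spaced particles.}
Let $z_i=R\nabla_w\ell_i$ with $R$ large. Since $R\ell_i-w\cdot z_i$ is constant, we may shift the weights and use the costs $q(x_1-y_i)-R\ell_i(w)$. Put $k_i(x_1)=q(x_1-y_i)+\psi_i$. The section of the $i$-th cell at $x_1$ is then $D_i(k(x_1)/R)$. The dual functional equals a constant minus $\G_R(y,\psi)/R$, where
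\[
\G_R(y,\psi)=\int_\TT G_R(k(x_1))\dd x_1,\qquad G_R(k)=R^2\big(G(k/R)-G(0)+\mu\cdot k/R\big).
\]
As $R\to\infty$, $G_R(k)\to\frac12D^2G(0)(k,k)$ in $C^2_{\rm loc}$. Moreover,
\[
\partial_{y_i}\G_R=-\int_{-1/2}^{1/2}s\,\partial_iG_R\big(k(y_i+s)\big)\dd s .
\]
This can be differentiated once more under the integral sign, because $q$ is Lipschitz and piecewise $C^1$. Hence $\G_R$ converges in $C^2_{\rm loc}$. By \eqref{eq:hess}, the limit is
\[
\G_\infty=\frac\delta2\sum_{j=1}^6\big[e(y_{j+1}-y_j)+(\psi_{j+1}-\psi_j)^2\big]+\delta\big[e(y_0-y_2)+(\psi_0-\psi_2)^2\big],
\]
where $e$ is the even periodic function
\[
e(d)=\int_\TT\big(q(s-d)-q(s)\big)^2\dd s=\tfrac1{12}d^2(1-d)^2\qquad(0\le d\le1).
\]

Normalise $y_2=0$ and $\psi_2=0$. We have $e''(0)=\frac16$ and $e''(\pm\frac16)=\frac1{36}$, and the sum of the six increments $y_{j+1}-y_j$ is locally constant. Therefore, for either sign, $\G_\infty$ has a non-degenerate local minimum at
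\begin{equation}\label{eq:twisted}
y_j=\pm\frac{j-2}6\quad(1\le j\le6),\qquad y_0=0,\qquad\psi=0 .
\end{equation}
For large $R$, it follows that $\G_R$ has a non-degenerate local minimum $(y^*,\psi^*)$, which converges to \eqref{eq:twisted}. Since $\G_R$ is convex in $\psi$, this proves (i).

The equation $\partial_{y_i}\G_R=0$ says that $\int_{L_i}s\dd x=0$. The areas of the sections of $L_i$ tend uniformly to $\mu_i$. Finally, $L_i$ is defined by the inequalities
\[
\tfrac12s^2-R\ell_i+\psi_i^*\le\tfrac12(s+y_i^*-y_j^*-n)^2-R\ell_j+\psi_j^*\qquad(0\le j\le6,\ n\in\Z),
\]
which are affine in $(s,w)$. This proves (ii).

\emph{Step 3: asymmetry.}
We have $S_s=D_2(k(s)/R)$, so $\varphi'\ne0$ on $L_2$ for large $R$. Uniformly in $s$,
\[
k_3-k_2\to q(s\mp\tfrac16)-q(s),\qquad k_1-k_2\to q(s\pm\tfrac16)-q(s),\qquad k_0-k_2\to0 .
\]
The first two limits are exchanged by $s\mapsto-s$. Expanding to first order in $h$, and using \eqref{eq:rays} with $\chi=1$, we find
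\begin{align*}
|S_s|-|S_{-s}|&=o(R^{-1}),\\
\J(S_s)-\J(S_{-s})&=\pm R^{-1}(\alpha_3-\alpha_1)\big(q(s-\tfrac16)-q(s+\tfrac16)\big)+o(R^{-1}).
\end{align*}
By (ii), $W(-s)=\int_s^{1/2}r|S_{-r}|\dd r$ for $0\le s<\frac12$. Thus $W>0$ on $(-\frac12,\frac12)$, and $W(-s)/W(s)=1+o(R^{-1})$ uniformly. Consequently
\[
\lim_{R\to\infty}R\kappa=\pm(\alpha_3-\alpha_1)\int_0^{1/2}s^{1/3}\Big(\frac{\mu_2(1-4s^2)}8\Big)^{2/3}\big(q(s-\tfrac16)-q(s+\tfrac16)\big)\dd s .
\]
The integrand is negative on $(0,\frac12)$. We choose the sign in \eqref{eq:twisted} that makes the limit negative, and then fix $R$ large.
\end{proof}

This configuration is fixed from now on. We denote its particle state by $P^*$. Up to a constant, $P^*$ coincides on $L_i$ with
\[
P_i(s,w)=-\tfrac12s^2+w\cdot z_i .
\]

\section{The cell problem}\label{sec:cell}

For $\e>0$ the function $P_i$ need not be stable. If $Q=Q(s,x_2)$ is smooth, then the third row and column of $\Qc[P_i+\e Q]$ vanish. By \eqref{eq:coeff}, its horizontal block is
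\begin{equation}\label{eq:A}
\e\,(D^2Q+\A)+O(\e^2),\qquad\A=\begin{pmatrix}2\varphi(x_2)&\frac12s\varphi'(x_2)\\[2pt]\frac12s\varphi'(x_2)&0\end{pmatrix}.
\end{equation}

\begin{defn}[Cell problem]
Let $\mathcal C_i$ be the convex set of functions $Q=Q(s,x_2)$ on the interior of $L_i$ such that $\partial_1Q\in L^1(L_i)$, $\partial_2Q\in L^2(L_i)$, and $D^2Q+\A\ge0$ in distributions. For $\Lambda\ge1$, the \emph{cell problem} is to minimise over $\mathcal C_i$ the functional
\[
I_{i,\Lambda}(Q)=\mathcal L_i(Q)+\frac\Lambda2\int_{L_i}(\partial_2Q)^2\dd x,\qquad\mathcal L_i(Q)=\int_{L_i}(s\,\partial_1Q+x_2\,\partial_2Q)\dd x .
\]
\end{defn}

Fix $C_1$ with $-C_1I\le\A\le C_1I$, and let $Q^0=\frac12C_1(s^2+x_2^2)$. Then $Q^0\in\mathcal C_i$, and $Q+Q^0$ is convex for every $Q\in\mathcal C_i$. Let $\bar x$ be the centroid of $L_i$ in the coordinates $x=(s,w)$. Its first component is zero. If $U$ is convex with $\nabla U\in L^1(L_i)$, and $\xi\in\partial U(\bar x)$, then
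\begin{equation}\label{eq:convex}
\int_{L_i}(x-\bar x)\cdot\nabla U=\int_{L_i}(x-\bar x)\cdot(\nabla U-\xi)\ge\int_{L_i}\big(U-U(\bar x)-\xi\cdot(x-\bar x)\big).
\end{equation}
The last two integrands are non-negative. Taking $U=Q+Q^0$ gives
\begin{equation}\label{eq:coerc}
I_{i,\Lambda}(Q)\ge\int_{L_i}\Big(\bar x_2\,\partial_2Q+\frac\Lambda2(\partial_2Q)^2\Big)-C\ge\frac\Lambda4\int_{L_i}(\partial_2Q)^2-C,
\end{equation}
with $C$ independent of $\Lambda$.

\begin{lemma}[Smooth competitors]\label{lem:smooth}
The infimum of $I_{i,\Lambda}$ over $\mathcal C_i$ equals its infimum over those $Q\in C_c^\infty(\R^2)$ for which $D^2Q+\A$ is positive definite on $L_i$.
\end{lemma}

The proof is in Appendix~\ref{app:dense}. The next result is where the asymmetry of $L_2$ is used.

\begin{prop}[Minimisers are tilted]\label{prop:tilt}
Let $\lambda\to\infty$ along a sequence, and let $Q_\lambda$ minimise $I_{2,\lambda^3}$ over $\mathcal C_2$. Then $\lambda^3\int_{L_2}s\,\partial_2Q_\lambda\dd x\to+\infty$.
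\end{prop}

\begin{proof}
We omit the cell index $2$. For $\omega\in[-1,1]$ define
\[
\Gamma_\omega=\tfrac14s^2B+\omega s\varphi+\omega^2x_2,\qquad V_\omega(s)=\langle\Gamma_\omega,\Gamma_\omega\rangle_{S_s},\qquad\mathcal V(\omega)=\frac32\int_{-1/2}^{1/2}W^{2/3}V_\omega^{1/3}\dd s .
\]
Then $\partial_2\Gamma_\omega=(\omega+\frac12s\varphi')^2$, and
\begin{equation}\label{eq:amgm}
\inf_{\gamma>0}\Big(W\gamma+\frac{V_\omega}{2\gamma^2}\Big)=\frac32W^{2/3}V_\omega^{1/3}.
\end{equation}
Since $W'=-s|S_s|$ and $W(\pm\frac12)=0$, every convex function $g(s)$ satisfies $\int_Lsg'\dd x=\int W\dd g'$.

\emph{Step 1: there exists $\omega>0$ with $\mathcal V(\omega)<\mathcal V(0)$.}
By the triangle inequality, $|V_\omega^{1/2}-V_0^{1/2}|\le C|\omega|$. Also $V_0^{1/2}\ge c_0s^2$. The inequality $|\alpha^{2/3}-\beta^{2/3}|\le|\alpha-\beta|\beta^{-1/3}$, valid for $\alpha\ge0$ and $\beta>0$, gives
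\[
|V_\omega^{1/3}-V_0^{1/3}|\le C|\omega||s|^{-2/3}.
\]
We may therefore differentiate $\mathcal V$ at $0$ under the integral sign. Since $V_0=\frac1{16}s^4\langle B,B\rangle_{S_s}$ and $\partial_\omega V_\omega|_{\omega=0}=\frac12s^3\langle B,\varphi\rangle_{S_s}$, we get $\mathcal V'(0)=4^{1/3}\kappa<0$.

\emph{Step 2: upper bound.}
We claim that, for any $\omega$ and any $\eta>0$, there are $Q'_\lambda\in\mathcal C$ such that, for large $\lambda$,
\begin{equation}\label{eq:upper}
\mathcal L(Q'_\lambda)+\frac{\lambda^3}2\int_L(\partial_2Q'_\lambda-\omega s)^2\le\lambda\big(\mathcal V(\omega)+\eta\big).
\end{equation}
Take $\gamma,\nu\in C^\infty([-\frac12,\frac12])$ with $\gamma>0$, and a constant $\rho>0$. Let $g''=\gamma$, and set
\[
n=\frac{\Gamma_\omega-\nu(s)}{\gamma(s)}+\rho x_2,\qquad Q'_\lambda=\lambda g(s)+\omega sx_2+\frac1\lambda\int_0^{x_2}n(s,r)\dd r .
\]
Then
\[
D^2Q'_\lambda+\A=\begin{pmatrix}\lambda\gamma+O(1)&\omega+\frac12s\varphi'+O(\lambda^{-1})\\[2pt]\omega+\frac12s\varphi'+O(\lambda^{-1})&\lambda^{-1}\big((\omega+\frac12s\varphi')^2/\gamma+\rho\big)\end{pmatrix}.
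\]
The determinant tends uniformly to $\gamma\rho>0$, so $Q'_\lambda\in\mathcal C$ for large $\lambda$. The left-hand side of \eqref{eq:upper} equals $\lambda\big(\int W\gamma\dd s+\frac12\int_Ln^2\big)+O(1)$.

Choose $\gamma$ uniformly close to $((V_\omega+\eta')/(W+\eta'))^{1/3}$, with $\eta'>0$ small. Then choose $\nu$ uniformly close to the mean of $\Gamma_\omega$ over $S_s$, and take $\rho$ small. By \eqref{eq:amgm} and dominated convergence, this proves \eqref{eq:upper}.

\emph{Step 3: lower bound.}
We claim that
\begin{equation}\label{eq:lower}
\liminf_{\lambda\to\infty}\lambda^{-1}I_{\lambda^3}(Q_\lambda)\ge\mathcal V(0).
\end{equation}
By Step 2 with $\omega=0$, we have $I_{\lambda^3}(Q_\lambda)\le C\lambda$. Hence $n_\lambda=\lambda\,\partial_2Q_\lambda$ is bounded in $L^2(L)$, by \eqref{eq:coerc}. The convex functions $U_\lambda=(Q_\lambda+Q^0)/\lambda$ satisfy
\[
\lambda^{-1}I_{\lambda^3}(Q_\lambda)=\int_L(x-\bar x)\cdot\nabla U_\lambda+\frac12\int_Ln_\lambda^2+o(1),\qquad\partial_2U_\lambda\to0\ \text{ in }L^2(L).
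\]
Pass to a subsequence that attains the lower limit and along which $n_\lambda\rightharpoonup n$. By \eqref{eq:convex}, we may also assume that, after subtracting affine functions of $s$, the $U_\lambda$ converge locally uniformly in the interior of $L$ to a convex function $g(s)$. Let $\gamma\ge0$ be the density of the absolutely continuous part of $g''$. Fatou's lemma, applied to the middle integral in \eqref{eq:convex}, gives
\begin{equation}\label{eq:fatou}
\liminf_{\lambda\to\infty}\lambda^{-1}I_{\lambda^3}(Q_\lambda)\ge\int W\gamma\dd s+\frac12\int_Ln^2 .
\end{equation}

Fix $k\in\R$. Evaluate the quadratic form $\lambda(D^2Q_\lambda+\A)\ge0$ at $(k/\lambda,1)$ and let $\lambda\to\infty$. This gives
\[
k^2g''+ks\varphi'+\partial_2n\ge0
\]
in distributions on the interior of the projection of $L$ onto the $(s,x_2)$-plane. Test with non-negative products $\chi_1(s)\chi_2(x_2)$, where $\chi_2$ runs through a countable dense family, and let $\chi_1$ concentrate at a point. By Lebesgue's differentiation theorem, for almost every $s$ and all rational $k$,
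\[
\partial_2n(s,\cdot)\ge-ks\varphi'-k^2\gamma(s)
\]
in distributions in $x_2$. Thus $\partial_2n(s,\cdot)$ is a Radon measure, and we may take the supremum over $k$. For $s\ne0$ this forces $\gamma(s)>0$ and
\[
\partial_2n(s,\cdot)\ge\frac{s^2(\varphi')^2}{4\gamma(s)}=\frac{\partial_2\Gamma_0}{\gamma(s)} .
\]
Both $n-\Gamma_0/\gamma$ and $\Gamma_0$ are therefore non-decreasing in $x_2$, so their covariance on $S_s$ is non-negative. Hence $\int_{S_s}n^2\ge\langle n,n\rangle_{S_s}\ge V_0/\gamma^2$. Now \eqref{eq:fatou} and \eqref{eq:amgm} give \eqref{eq:lower}.

\emph{Step 4: conclusion.}
Take $\omega$ from Step 1 and $\eta=\frac12(\mathcal V(0)-\mathcal V(\omega))$. Write $N=\partial_2Q_\lambda$ and $\partial_2Q'_\lambda=N'+\omega s$. Minimality of $Q_\lambda$ on the segment from $Q_\lambda$ to $Q'_\lambda$ gives
\[
\mathcal L(Q'_\lambda)-\mathcal L(Q_\lambda)+\lambda^3\int_LN(N'+\omega s-N)\ge0 .
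\]
Since $N(N-N')\ge\frac12N^2-\frac12(N')^2$, we conclude from \eqref{eq:upper} and \eqref{eq:lower} that
\[
\omega\lambda^3\int_LsN\ge I_{\lambda^3}(Q_\lambda)-\mathcal L(Q'_\lambda)-\frac{\lambda^3}2\int_L(N')^2\ge\lambda\big(\eta-o(1)\big).\qedhere
\]
\end{proof}

\begin{cor}\label{cor:Lambda}
There exist $\Lambda_0,\dots,\Lambda_6\ge1$ such that, whenever $Q_i$ minimises $I_i:=I_{i,\Lambda_i}$ over $\mathcal C_i$ for each $i$,
\[
\sum_i\Lambda_i\int_{L_i}s\,\partial_2Q_i\dd x\ge1 .
\]
\end{cor}

\begin{proof}
Take $\Lambda_i=1$ for $i\ne2$. The corresponding terms are bounded by a fixed constant, by \eqref{eq:coerc} and comparison with $Q^0$. Now take $\Lambda_2$ large and apply Proposition~\ref{prop:tilt}.
\end{proof}

\section{Maximisers for variable Coriolis parameter}\label{sec:max}

Choose smooth bounded functions $\Lambda\ge1$ and $\widehat M$ on $\R$ with $\Lambda(\theta_i)=\Lambda_i$ and $\widehat M(\theta_i)=M_i$. For a stable state $P$, let $N=(M-\widehat M(\theta))/\e$ and define
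\begin{equation}\label{eq:Phi}
\Phi_\e(P)=H(P)-\frac\e2\int_\Omega\Lambda(\theta)N^2\dd\sigma,\qquad\Fl_\e(P)=-\int_\Omega\big(M+\Lambda(\theta)N\big)\partial_1P\dd\sigma .
\end{equation}
Both functionals are continuous in $H^1$ and translation invariant. In Section~\ref{sec:nonex} we will see that $\Fl_\e$ is the rate of change of $\Phi_\e$ along weak solutions.

Let $d(P)$ be the $H^1$-distance from $P$ to the set of translates of $P^*$, and let $\nu^*=\sum_i\mu_i\delta_{\theta_i}$. For $r>0$ define
\[
\Nb_\e=\{P\text{ stable}:d(P)\le r\},\qquad\K_\e=\{P\in\Nb_\e:\theta_\#\sigma=\nu^*\}.
\]

\begin{thm}[Positive flux at the maximisers]\label{thm:max}
There exists $r>0$ such that, for all sufficiently small $\e>0$, $\Phi_\e$ attains its maximum on $\K_\e$, and every maximiser $P$ satisfies $d(P)<r$ and $\Fl_\e(P)>0$.
\end{thm}

We need three lemmas. Below, $W_2$ denotes the quadratic Wasserstein distance between measures on $\R$ of mass $|\Omega|$.

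\begin{lemma}[Compactness]\label{lem:compact}
Fix $\e$ such that $\K_\e\ne\emptyset$. Suppose that $P_n\in\Nb_\e$, that $W_2((\partial_3P_n)_\#\sigma,\nu^*)\to0$, and that $\liminf_n\Phi_\e(P_n)\ge\sup_{\K_\e}\Phi_\e$. Then a subsequence of $P_n$ converges in $H^1$ to a maximiser of $\Phi_\e$ on $\K_\e$.
\end{lemma}

\begin{proof}
Take a subsequence and a limit $P$ as in Lemma~\ref{lem:stable}(b). Then $P\in\K_\e$. The derivatives $\partial_1P_n$ converge in $L^2$ because they are uniformly bounded. The derivatives $\partial_3P_n$ converge in $L^2$ because their norms converge. As $H$ is affine in $\nabla_wP$, we have $H(P_n)\to H(P)$.

By Fatou's lemma, $\Phi_\e(P)\ge\limsup_n\Phi_\e(P_n)$. Hence $P$ is a maximiser and $\int\Lambda(\theta)N^2\dd\sigma$ converges along the subsequence to its value at $P$. Together with almost everywhere convergence, this shows that $\Lambda(\theta)^{1/2}N$ converges in $L^2$. Hence so does $M=\partial_2P_n$.
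\end{proof}

By Proposition~\ref{prop:twist}(i), $y^*$ has a compact, translation-invariant neighbourhood $\mathcal U\subset\TT^7$ in which the only maximisers of $\T_0$ are the translates of $y^*$. Set
\[
\T^*_\e=\max_{\mathcal U}\T_\e,\qquad C_*=\sum_i\int_{L_i}\varphi\,s^2\dd x .
\]

\begin{lemma}[Lower bound]\label{lem:recovery}
For each fixed $r>0$, the set $\K_\e$ is non-empty for small $\e$, and
\[
\liminf_{\e\to0}\frac1\e\Big(\sup_{\K_\e}\Phi_\e-\T_\e^*\Big)\ge-C_*-\sum_i\inf_{\mathcal C_i}I_i .
\]
\end{lemma}

\begin{proof}
Let $Q_i$ be smooth competitors as in Lemma~\ref{lem:smooth}. Let $y^\e$ maximise $\T_\e$ on $\mathcal U$, translated so that $y^\e\to y^*$. Define
\[
c_i^\e(x)=-\max_{n\in\Z}\,(P_i+\e Q_i)(x_1-y_i^\e-n,w).
\]
These functions converge uniformly to $c(\cdot\,;y_i^*,z_i)$. Their differences have negligible level sets, because $\partial_3c_i^\e=-\theta_i$. By Theorem~\ref{thm:sdot}(a) there are weights $\psi^\e\to\psi^*$ for which the cells $\Omega_i$ have mass $\sigma(\Omega_i)=\mu_i$. Put $P=-\min_i(c_i^\e+\psi_i^\e)$. Then $\theta_\#\sigma=\nu^*$, and $P\to P^*$ in $H^1$.

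Locally, $P$ is the maximum of finitely many smooth functions of the form $P_i+\e Q_i-\psi_i^\e$. Such a function attains the maximum only at points whose coordinates $(s,w)$ are within distance $o(1)$ of $L_i$. At these points it satisfies \eqref{eq:Q}, by \eqref{eq:A}. Since $P$ is semiconvex, the singular part of $D^2P$ is non-negative. Almost everywhere, the gradient and pointwise Hessian of $P$ are those of a function attaining the maximum. Thus $P$ is stable, and $P\in\K_\e$.

Finally, by \eqref{eq:coeff},
\[
\Phi_\e(P)=\sum_i\int_{\Omega_i}\Big(\frac{s^2}2-w\cdot z_i-\e\Big[\varphi s^2+s\,\partial_1Q_i+x_2\,\partial_2Q_i+\frac{\Lambda_i}2(\partial_2Q_i)^2\Big]\Big)\dd\sigma+O(\e^2).
\]
We have $\frac12s^2\ge q(s)$ and $\sigma(\Omega_i)=\mu_i$. So the terms without a factor $\e$ contribute at least $\T_\e(y^\e)=\T_\e^*$. The other terms contribute $-\e(C_*+\sum_iI_i(Q_i))+o(\e)$.
\end{proof}

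For the matching upper bound we compare a general $P\in\K_\e$ with a particle state. Translate $P$ so that $\|\nabla P-\nabla P^*\|_{L^2}\le r$. Let $\Omega_i=\{\theta=\theta_i\}$, and let $Y=(x_1+\partial_1\widetilde P,\nabla_w\widetilde P)$, with $\widetilde P$ as in Lemma~\ref{lem:stable}(a). Convexity and periodicity give
\begin{equation}\label{eq:opt}
c(x';Y(x))+\widetilde P(x')\ge c(x;Y(x))+\widetilde P(x),\qquad c(x;Y(x))=\tfrac12(\partial_1\widetilde P)^2-w\cdot\nabla_w\widetilde P
\end{equation}
for almost every $x$ and all $x'$. In particular $|\partial_1\widetilde P|\le\frac12$. By \eqref{eq:coeff} and the second formula in \eqref{eq:opt},
\begin{equation}\label{eq:Hc}
H(P)=\int_\Omega c(x;Y)\dd\sigma+\e\int_\Omega\big[(C_0-\varphi)(\partial_1P)^2-C_0\,w\cdot\nabla_wP+C_0x_2^2\big]\dd\sigma+O(\e^2).
\end{equation}

On $\Omega_i$, replace $Y_1$ by its representative modulo $1$ in $y_i^*+(-\frac12,\frac12]$. Let $\hat y_i$ be the $\sigma$-mean of $Y_1$ over $\Omega_i$, and define
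\[
\eta=(\eta_1,\eta_w)=Y-(\hat y_i,z_i)\qquad\text{on }\Omega_i .
\]
Note that $|\eta_w|\le\e(|N|+C)$. Let $\widehat L_i$ be the optimal cells for $\T_\e(\hat y)$, with coordinates $(s',w')$, where $s'=x_1'-\hat y_i\in[-\frac12,\frac12]$.

Let $\pi_i(x',x)$ be any coupling of $\sigma|_{\widehat L_i}$ and $\sigma|_{\Omega_i}$. Both marginals of $\sum_i\pi_i$ equal $\sigma$. Integrating \eqref{eq:opt} against this measure, and using $q(s'-\eta_1)\le\frac12(s'-\eta_1)^2$, we obtain
\begin{equation}\label{eq:star}
\int_\Omega c(x;Y)\dd\sigma\le\T_\e(\hat y)+\sum_i\int\big(\tfrac12\eta_1(x)^2-s'\eta_1(x)-w'\cdot\eta_w(x)\big)\dd\pi_i .
\end{equation}

\begin{lemma}[Coercivity]\label{lem:coercive}
If $r$ and $\e$ are sufficiently small, then every $P\in\K_\e$ satisfies $\hat y\in\mathcal U$, $|\eta_1|\le\frac23$, and
\[
\Phi_\e(P)\le\T_\e(\hat y)-c_0\int_\Omega|\eta_1|\dd\sigma-\frac\e4\int_\Omega N^2\dd\sigma+C\e .
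\]
\end{lemma}

\begin{proof}
In this proof $o(1)$ refers to the limit $(r,\e)\to0$, uniformly in $P$. As $\nabla P$ is close to $\nabla P^*$, we have $|\Omega_i\triangle L_i|=o(1)$, $\hat y=y^*+o(1)$, $\|\eta_1\|_{L^1}=o(1)$ and $|\eta_1|\le\frac12+o(1)$. The weights of the cells $\widehat L_i$ are $\psi^*+o(1)$. Let $\varrho$ be the distribution of $s'$ under $\sigma|_{\widehat L_i}$. By Proposition~\ref{prop:twist}(ii), the density of $\varrho$ on $[-\frac12,\frac12]$ lies between two positive constants, and $\int s'\dd\varrho=o(1)$.

Choose $\pi_i$ so that $\eta_1(x)=h(s')$ for a non-decreasing function $h$, and let $k=h-h(0)$. Since $\int h\dd\varrho=0$,
\[
\mu_i|h(0)|\le\int|k|\dd\varrho,\qquad\int|h|\dd\varrho\le2\int|k|\dd\varrho,\qquad\int h^2\dd\varrho\le\int k^2\dd\varrho .
\]
Since $h$ is monotone and small in $L^1$, we have $k=o(1)$ on $[-\frac13,\frac13]$ and $|k|\le\frac12+o(1)$ everywhere. Hence $\frac12k^2\le\frac45|s'||k|+o(1)|k|$. Moreover $s'k=|s'||k|$. Therefore
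\[
\int\big(s'h-\tfrac12h^2\big)\dd\varrho\ge\frac15\int|s'||k|\dd\varrho-o(1)\int|k|\dd\varrho\ge c_0\int|h|\dd\varrho .
\]
The last step uses that $|k|$ increases with $|s'|$ on each side of $0$. Now combine this with \eqref{eq:Hc}, \eqref{eq:star}, the bound on $\eta_w$, and $\Lambda\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
Fix $r$ as in Lemma~\ref{lem:coercive}. Maximisers exist by Lemmas~\ref{lem:compact} and~\ref{lem:recovery}. Let $P=P_\e$ be maximisers along any sequence $\e\to0$. It suffices to find a subsequence along which $d(P)\to0$ and $\lim\Fl_\e(P)\ge1$.

\emph{Step 1: convergence to the particle state.}
By Lemmas~\ref{lem:recovery} and~\ref{lem:coercive},
\begin{equation}\label{eq:bounds}
\|\eta_1\|_{L^1}+\|\eta_w\|_{L^2}\le C\e,\qquad\|N\|_{L^2}\le C,\qquad\T_\e(\hat y)\ge\T_\e^*-C\e .
\end{equation}
After translating $P$, and with it $\hat y$ and $\eta$, we may therefore assume that $\hat y\to y^*$. Write $c_i=c(\cdot\,;y_i^*,z_i)$. By \eqref{eq:star} and \eqref{eq:bounds}, $\sum_i\int_{\Omega_i}c_i\dd\sigma\le\T_0(y^*)+o(1)$. Since $\sigma(\Omega_i)=\mu_i$, this means that
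\[
\sum_i\int_{\Omega_i}\Big(c_i+\psi_i^*-\min_j(c_j+\psi_j^*)\Big)\dd\sigma\to0 .
\]
The $i$-th integrand is non-negative, and positive outside $L_i$. Hence $|\Omega_i\triangle L_i|\to0$. By \eqref{eq:bounds} and $|\partial_1\widetilde P|\le\frac12$, it follows that $P\to P^*$ in $H^1$.

\emph{Step 2: rescaling in each cell.}
Fix $i$ and use the coordinate $s=x_1-\hat y_i$. Let $K$ be a compact convex subset of the interior of $L_i$. Gradients of convex functions converge locally uniformly when the limit is affine. Since $\theta$ takes only seven values, for small $\e$ we have $K\subset\Omega_i\cap\widehat L_i$ up to a null set. Moreover, on $K$,
\[
\eta=\e\nabla U_\e,\qquad\text{where }U_\e=(\widetilde P-P_i)/\e\text{ is convex}.
\]
By \eqref{eq:bounds}, along a subsequence and up to constants, $U_\e$ converges locally uniformly in the interior of $L_i$ to a convex function $U_i$. The gradients converge almost everywhere and are locally bounded. By Fatou's lemma, $\nabla U_i\in L^1(L_i)$. It follows that
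\begin{equation}\label{eq:QU}
\frac{P-P_i}\e=(1+C_0\e)U_\e+C_0\big(P_i-\tfrac12x_2^2\big)\ \longrightarrow\ Q_i:=U_i+C_0\big(P_i-\tfrac12x_2^2\big).
\end{equation}
On $K$, the left-hand side is independent of $x_3$, and its derivative in $x_2$ is $N$. Hence $Q_i=Q_i(s,x_2)$, $N\to\partial_2Q_i$ in $L^2(K)$, and $\partial_2Q_i\in L^2(L_i)$. Divide \eqref{eq:Q} by $\e$ and pass to the limit, using $\partial_1P\to-s$. This gives $D^2Q_i+\A\ge0$, so $Q_i\in\mathcal C_i$.

\emph{Step 3: the sharp upper bound.}
Let $\delta>0$ be small, and choose $K$ with $|L_i\setminus K|<\delta$. For small $\e$,
\[
\sigma(\Omega_i\setminus K)=\sigma(\widehat L_i\setminus K)<2\delta .
\]
Split $\Omega_i\setminus K$ into sets $Z^\pm$ on which $\pm\eta_1\ge0$. Choose $K^\pm\subset K\cap\{\pm s>\frac13\}$ with $\sigma(K^\pm)=\sigma(Z^\pm)$. Define $\pi_i$ by coupling
\begin{itemize}
\item $x\in Z^\pm$ with $x'\in K^\pm$,
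\item $x\in K^+\cup K^-$ with $x'\in\widehat L_i\setminus K$,
\item every other point of $K$ with itself.
\end{itemize}
For $x\in Z^\pm$ we have $\frac12\eta_1^2-s'\eta_1\le0$, because $|\eta_1|\le\frac23$. By \eqref{eq:bounds}, the term $w'\cdot\eta_w$ contributes at most $C\e\sqrt\delta$ on these sets. On $K$, $\eta/\e$ is bounded and converges to $\nabla U_i$ in $L^1$. Therefore the upper limit of $\e^{-1}$ times the $i$-th integral on the right of \eqref{eq:star} is at most
\[
-\int_K(s,w)\cdot\nabla U_i\dd x+C\sup_{Z\subset L_i,\ |Z|\le3\delta}\int_Z|\nabla U_i|\dd x+C\sqrt\delta .
\]
As $\delta\to0$, this tends to $-\int_{L_i}(s,w)\cdot\nabla U_i\dd x$. By \eqref{eq:QU},
\[
-(s,w)\cdot\nabla U_i=-(s,w)\cdot\nabla Q_i-C_0\big(s^2-w\cdot z_i+x_2^2\big).
\]
The terms containing $C_0$ cancel against the limit of those in \eqref{eq:Hc}. Using $\T_\e(\hat y)\le\T_\e^*$, and Fatou's lemma for the term in $N^2$, we conclude that
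\[
\limsup_{\e\to0}\frac1\e\big(\Phi_\e(P)-\T_\e^*\big)\le-C_*-\sum_iI_i(Q_i).
\]
Comparison with Lemma~\ref{lem:recovery} shows that each $Q_i$ minimises $I_i$ over $\mathcal C_i$.

\emph{Step 4: the flux.}
Since $\partial_1P$ is bounded and $\|N\|_{L^2}\le C$, the set $\Omega_i\setminus K$ contributes $O(\sqrt\delta)$ to $\Fl_\e(P)$. Hence
\[
\lim_{\e\to0}\Fl_\e(P)=\sum_i\int_{L_i}(M_i+\Lambda_i\,\partial_2Q_i)\,s\dd x\ge1,
\]
by Proposition~\ref{prop:twist}(ii) and Corollary~\ref{cor:Lambda}.
\end{proof}

\section{Non-existence of weak solutions}\label{sec:nonex}

We can now prove the main theorems. Fix $r$ and $\e$ as in Theorem~\ref{thm:max}. Let $\overline P$ be a maximiser of $\Phi_\e$ on $\K_\e$, and put $\overline\Phi=\Phi_\e(\overline P)$.

\begin{proof}[Proof of Theorem~\ref{thm:loss}]
Let $P_t$ be a continuous curve of stable states satisfying \eqref{eq:law}. Since $\partial_1P$ is bounded and $\nabla_wP\in C([0,\tau];L^2)$, a cut-off argument extends \eqref{eq:law} to all $\zeta\in C^1(\R^2)$ with $|\zeta(z)|\le C(1+|z|^2)$ and $|\partial_M\zeta(z)|\le C(1+|z|)$. Taking $\zeta=\zeta(\theta)$ shows that $\theta_\#\sigma$ does not depend on $t$. Next take
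\[
\zeta(M,\theta)=\frac12M^2+\frac{\Lambda(\theta)}{2\e}\big(M-\widehat M(\theta)\big)^2 .
\]
By \eqref{eq:H} and \eqref{eq:Phi}, $\Phi_\e-E+\int\zeta\dd\sigma$ is a constant. Therefore
\begin{equation}\label{eq:balance}
\Phi_\e(P_t)=\Phi_\e(P_0)+E(P_t)-E(P_0)+\int_0^t\Fl_\e(P_{t'})\dd t' .
\end{equation}

By Lemma~\ref{lem:compact} and Theorem~\ref{thm:max}, there exists $\rho>0$ such that, for $P\in\Nb_\e$,
\begin{equation}\label{eq:trap}
W_2(\theta_\#\sigma,\nu^*)\le\rho\ \text{ and }\ \Phi_\e(P)\ge\overline\Phi-\rho\quad\Longrightarrow\quad d(P)<r\ \text{ and }\ \Fl_\e(P)\ge\rho .
\end{equation}
Indeed, counterexamples with $\rho\to0$ would have a subsequence converging to a maximiser with $d=r$ or $\Fl_\e\le0$.

Suppose that the theorem fails for the state $\overline P$ and some $\tau>0$. Then there are curves $P^n$ as above with $P_0^n\to\overline P$ in $H^1$ and $E(P_t^n)\ge E(P_0^n)-1/n$ on $[0,\tau]$. Their distributions of $\theta$ are constant in time and converge to $\nu^*$ in $W_2$.

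For large $n$, let $[0,t_n]\subset[0,\tau]$ be the maximal interval on which $d(P_t^n)\le r$ and $\Phi_\e(P_t^n)\ge\overline\Phi-\rho$. On this interval, \eqref{eq:balance} and \eqref{eq:trap} give
\[
d(P_t^n)<r,\qquad\Phi_\e(P_t^n)\ge\overline\Phi-o(1)+\rho t .
\]
Both defining inequalities are thus strict at $t_n$, so $t_n=\tau$. Hence $\liminf_n\Phi_\e(P_\tau^n)\ge\overline\Phi+\rho\tau$. But by Lemma~\ref{lem:compact}, a subsequence of $P_\tau^n$ converges in $H^1$ to a state with $\Phi_\e=\overline\Phi$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $\tau$, take $\overline p$ and $\delta$ from Theorem~\ref{thm:loss}. By Lemma~\ref{lem:stable}(c), there is a smooth, strictly stable $p_0$ with $\|\nabla p_0-\nabla\overline p\|_{L^2}\le\delta$. By Theorem~\ref{thm:loss}, any continuous curve of stable states on $[0,\tau]$ that starts at $p_0$ and satisfies \eqref{eq:law} violates \eqref{eq:energy}.
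\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:lag}}\label{app:lag}

Here we use the original coordinates. By \eqref{eq:lag}, $m_t(X_t)$ has a version that is absolutely continuous along almost every trajectory. For this version,
\[
\frac{\mathrm d}{\mathrm dt}M_t(X_t)=\partial_1p_t(X_t),\qquad\frac{\mathrm d}{\mathrm dt}\big(\tfrac12|m_t|^2-\theta_tx_3\big)(X_t)=-\dot X_t\cdot\nabla p_t(X_t).
\]
Since $X_t$ preserves measure and $\theta_t(X_t)$ is constant, the first identity and the chain rule give \eqref{eq:law}.

For $\chi\in C^1(\overline\Omega)$, the integral $\int_\Omega\chi(X_t)\dd x$ is constant in time. Differentiating it for a countable dense set of $\chi$, we find that, for almost every $t$,
\[
\int_\Omega\dot X_t\cdot\nabla\chi(X_t)\dd x=0\qquad\forall\,\chi\in C^1(\overline\Omega).
\]
A Lipschitz function can be approximated by smooth functions whose gradients converge boundedly almost everywhere. The identity therefore holds for $\chi=p_t$, which gives \eqref{eq:energy}.\qed

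\section{Smooth approximation}\label{app:dense}

\begin{proof}[Proof of Lemma~\ref{lem:stable}(c)]
Let $P$ be stable and $\delta\in(0,1)$. Since $\Qc$ is affine, the function $P'=(1-\delta)P+\frac\delta2|w|^2$ satisfies $\Qc[P']\ge\delta\operatorname{diag}(f^2,1,1)$. For $\vartheta<1$ close to $1$, the function $P''(x)=P'(x_1,\vartheta w)$ is defined on a neighbourhood of $\overline\Omega$. There it satisfies
\[
D^2P''+f(\vartheta x_2)^2\,e_1\otimes e_1-\vartheta\,b(\vartheta x_2)\,\partial_1P''\;e_1\odot e_2\ge\tfrac\delta2I .
\]
Mollify this inequality. Since $|\partial_1P''|\le2$ and the coefficients are smooth, the mollified left-hand side differs from $\Qc$ of the mollified function by an error that tends to zero uniformly on $\overline\Omega$, as $\vartheta\to1$ and the mollification radius tends to zero. This gives smooth, strictly stable states converging to $P'$ in $H^1$. Finally let $\delta\to0$.
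\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Let $Q\in\mathcal C_i$ and $\vartheta<1$. The function $Q_\vartheta(x)=\vartheta^{-2}Q(\bar x+\vartheta(x-\bar x))$ is defined and Lipschitz on a neighbourhood of $L_i$. It satisfies $D^2Q_\vartheta\ge-\A(\bar x+\vartheta(x-\bar x))$. By continuity of dilations in $L^1$ and $L^2$, we have $I_{i,\Lambda}(Q_\vartheta)\to I_{i,\Lambda}(Q)$ as $\vartheta\to1$.

Mollify $Q_\vartheta$ in $(s,x_2)$, add $\delta(s^2+x_2^2)$, and multiply by a cut-off function that equals $1$ near the projection of $L_i$. Since $\A$ is uniformly continuous, the result is an admissible smooth competitor once $1-\vartheta$ and the mollification radius are small compared with $\delta$. Letting all three parameters tend to zero proves the lemma.
\end{proof}

\end{document}
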